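\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\Fp}{{\bf F}_p}
\newcommand{\Fbar}{\overline{\bf F}_p}
\newcommand{\Zbar}{\overline{\bf Z}_p}
\newcommand{\Qbar}{\overline{\bf Q}_p}
\newcommand{\cO}{{\cal O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill$\square$\vspace{3mm}}

\begin{document}

\title{On lifting Galois representations into reductive groups in the defining characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
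\maketitle

\section{Introduction}

Let $F$ be a global function field with absolute Galois group $\Gamma$, let $H$ be a reductive group, not necessarily connected, and let
$$\rhobar:\Gamma \rightarrow H(\Fbar)$$
be a continuous homomorphism. When $H=GL_n$ and the characteristic of $F$ is not $p$, the analogue of Serre's conjecture for $\rhobar$ was established under various hypotheses in [dJ], [BK] and [FKP]. The proofs have two ingredients:
\begin{enumerate}
\item A lift of $\rhobar$ to characteristic zero. It comes either from de Jong's finiteness theorem for deformation rings or from Ramakrishna's auxiliary primes [R].
\item The Langlands correspondence, which attaches a cusp form to the lift.
\end{enumerate}
Conjecture D of [FKP] predicts that lifts with Zariski dense image exist for every $L$-group and every $\rhobar$, even the trivial one. It too excludes characteristic $p$.

We treat the case in which $F$ has characteristic $p$. Here lifts to characteristic zero are plentiful. For $GL_n$ they were constructed by B\"ockle and by Emerton and Kisin (see [EK, Theorem 0.2] and [Lu, Section 1.1]). But by theorems of Tsuzuki and Abe, a lift can correspond to a cusp form only if every inertia group has finite image, and those constructions do not give this. Neither method of step 1 carries over. De Jong's finiteness fails ([La], see also [LX]). Ramakrishna's primes use the pro-$p$ part of tame inertia, which is now trivial.

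Our main result (Theorem \ref{main}) is that the only obstructions are local. If $\rhobar$ lifts with finite inertia at each place, then it has a global lift with finite inertia everywhere, whose Zariski closure contains the derived group. Nothing is assumed about the image of $\rhobar$. The theorem holds for every $H$ when $p\geq 5$, and for many groups, such as $E_8$ and $GL_n$ with $n\geq 5$, for all $p$.

Here is the idea for $GL_n$. We start with a family of lifts that are allowed infinite ramification at one extra place $v_0$. Removing that ramification means solving finitely many equations on the family, about which we know nothing. So we change the equations. We add places at which inertia has eigenvalues that are powers of a root of unity $\zeta=1+\epsilon$ of $p$-power order. If Frobenius at such a place is $1+\epsilon Y$, then inertia is generated by $1+\epsilon Z$, where $Z$ is a combination of spectral projectors of $Y$. Artin--Schreier theory lets us add $Z$ both to the equations and to Frobenius at later places. We show in Proposition \ref{density} that sums and spectral projectors suffice to approximate arbitrary functions on the family. The equations can therefore be made part of a system of parameters, and then they have a solution in characteristic zero.

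Several of the devices are borrowed. Trading one ramified prime for another while keeping a congruence is the level substitution of [K, Section 4]. Auxiliary primes at which $\rhobar$ is trivial were introduced in [HR]. Diagonal inertia of $p$-power order, expanded in powers of $\zeta-1$, is used in [Lu] when the characteristic is not $p$. We count dimensions relative to local lifting rings as in [Ki], and we get a lift from finiteness and a dimension bound as in [dJ] and [KW].

\section{Galois representations and cusp forms}

From now on $F$ has characteristic $p$. We fix the following.
\begin{itemize}
\item A smooth affine group scheme $H$ over ${\bf Z}_p$, with $H^0$ split reductive and $H/H^0$ finite and constant. We write $H^{\rm der}$ for the derived group of $H^0$, $G$ for its simply connected cover, and $\ad:H\rightarrow \Aut(G)$ for the conjugation action.
\item A continuous homomorphism $\rhobar:\Gamma\rightarrow H(\Fbar)$. The field that it cuts out is $K$.
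\item A finite set $S$ of places containing those where $\rhobar$ ramifies.
\end{itemize}
We assume that one of the following holds, and refer to this as $(*)$:
\begin{itemize}
\item $p\geq 5$;
\item $p=3$ and $G$ has no simple factor of type $A_2$ or $G_2$;
\item $p=2$ and each simple factor has type $E_6$, $E_7$, $E_8$, or $A_r$ with $r\neq 1,3$.
\end{itemize}

\subsection{Lifts}

We write $I_v\subset\Gamma_v$ for inertia and decomposition groups at $v$, and $\Gamma_\Sigma$ for the Galois group of the maximal extension unramified outside $\Sigma$. A {\it lift} of $\rhobar$, or of $\rhobar|_{\Gamma_v}$, is a continuous homomorphism reducing to it, with values in the points of $H$ over the integers of a finite extension of ${\bf Q}_p$.

\begin{definition}
A lift $\rho$ of $\rhobar$ has {\bf finite local monodromy} if $\rho(I_v)$ is finite for all $v$ and trivial for almost all $v$.
\end{definition}

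This imposes a local condition on $\rhobar$. For example, if $p$ is odd then finite $p$-subgroups of $GL_2(\Qbar)$ are abelian of rank at most 2. So a representation into $GL_2(\Fbar)$ has no such lift if some wild inertia group has image $({\bf Z}/p)^3$.

\subsection{Cusp forms}

Fix an isomorphism $\Qbar\simeq{\bf C}$. A representation $\rho:\Gamma_\Sigma\rightarrow GL_n(\Qbar)$, with $\Sigma$ finite, is {\it cuspidal} if its Frobenius eigenvalues at almost all places are the Satake parameters of a cuspidal automorphic representation of $GL_n({\bf A}_F)$ with central character of finite order.

We use two theorems about a smooth curve $U$ with function field $F$. By Tsuzuki's theorem, $p$-adic representations of $\pi_1(U)$ with finite local monodromy are equivalent to overconvergent unit-root $F$-isocrystals on $U$ ([Ts]; see [Ke, Theorem 2.3.7] and [Ko, Section 2] for coefficients). By Abe's theorem [A], irreducible overconvergent $F$-isocrystals of rank $n$ with determinant of finite order correspond to those cuspidal representations as above that are unramified on $U$, compatibly with Frobenius eigenvalues. Together with Chebotarev's theorem, these show that {\it $\rho$ is cuspidal if and only if it is irreducible, has determinant of finite order, and has finite local monodromy.}

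\subsection{The lifting theorem}

\begin{theorem}\label{main}
Assume $(*)$. Suppose that for each $v\in S$ we are given a lift $\rho_v$ of $\rhobar|_{\Gamma_v}$ with $\rho_v(I_v)$ finite. Then $\rhobar$ has a lift $\rho$ such that:
\begin{enumerate}
\item $\rho$ has finite local monodromy;
\item the Zariski closure of $\rho(\Gamma)$ has identity component $H^{\rm der}$;
\item for $v\in S$, the restrictions of $\ad\circ\rho$ and $\ad\circ\rho_v$ to $I_v$ are conjugate in $\Aut(G)(\Qbar)$.
\end{enumerate}
\end{theorem}

\begin{cor}
Assume $(*)$. Every tamely ramified $\rhobar$, in particular the trivial one, has a lift with properties 1 and 2.
\end{cor}

\pf The group $\Gamma_v/\ker(\rhobar|_{I_v})$ has Sylow pro-$p$ subgroup ${\bf Z}_p$. So it has $p$-cohomological dimension 1, and its homomorphism to $H(\Fbar)$ lifts. \epf

The next corollary follows at once from Section 2.2.

\begin{cor}
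If $H$ is connected and $\rho$ is as in Theorem \ref{main}, then $r\circ\rho$ is cuspidal for every irreducible algebraic representation $r$ of $H_{\Qbar}$. For $(n,p)\neq(2,2),(3,3),(4,2)$, a representation $\rhobar:\Gamma\rightarrow GL_n(\Fbar)$, semisimple or not, has a cuspidal lift if and only if every $\rhobar|_{\Gamma_v}$ has a lift with finite image on $I_v$.
\end{cor}

The main case of Theorem \ref{main} is the following one. Let $G$ be almost simple, with split maximal torus $T$, centre $Z_G$ and group of pinned automorphisms $O$. Put
$$\widetilde H=((G\times T)/Z_G)\rtimes O,\qquad C=\widetilde H/G=(T/Z_G)\rtimes O,$$
with $Z_G$ embedded antidiagonally. Let $\nu:\widetilde H\rightarrow C$ be the projection. If $\rhobar$ takes values in $\widetilde H$, let $\mu$ be the Teichm\"uller lift of $\nu\circ\rhobar$.

\begin{theorem}\label{simple}
Assume $(*)$, with $G$ almost simple and $H=\widetilde H$. For $v\in S$ let $\rho_v$ be a lift of $\rhobar|_{\Gamma_v}$ with $\nu\circ\rho_v=\mu$ and $\rho_v(I_v)$ finite. Then $\rhobar$ has a lift $\rho$ with $\nu\circ\rho=\mu$ and finite local monodromy, such that the Zariski closure of $\rho(\Gamma)$ contains $G$, and $\rho|_{I_v}$ is $G(\Qbar)$-conjugate to $\rho_v|_{I_v}$ for $v\in S$.
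\end{theorem}

We prove this in Section 3 and deduce Theorem \ref{main} in Section 4.

\section{Proof of Theorem \ref{simple}}

\subsection{Some preliminaries}

We first record the Galois cohomology that we need. It holds for any global field of characteristic $p$.

\begin{prop}\label{coh}
Let $\Sigma$ be a non-empty finite set of places and $M$ a finite $\Fp[\Gamma_\Sigma]$-module.
\begin{enumerate}
\item $H^2(\Gamma_\Sigma,M)=0$, and each $\Gamma_v$ has $p$-cohomological dimension at most 1.
\item For $w\in\Sigma$, the map $H^1(\Gamma_\Sigma,M)\rightarrow\bigoplus_{v\in\Sigma-\{w\}}H^1(\Gamma_v,M)$ is surjective.
\item The map $\loc_\Sigma:H^1(\Gamma_\Sigma,M)\rightarrow\bigoplus_{v\in\Sigma}H^1(\Gamma_v,M)$ has finite kernel and cokernel, and
$$\dim{\rm coker}(\loc_\Sigma)-\dim\ker(\loc_\Sigma)=\sum_{v\in\Sigma}h^0(\Gamma_v,M)-h^0(\Gamma,M).$$
\end{enumerate}
\end{prop}

\pf Let $\cal X$ be the smooth projective curve of $F$ and $U={\cal X}-\Sigma$. If $j:U\rightarrow V$ is the inclusion into an open subset of $\cal X$, the map $j_!M\rightarrow Rj_*M$ gives a long exact sequence
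$$H^i(V,j_!M)\rightarrow H^i(U,M)\rightarrow\bigoplus_{v\in V-U}H^i(\Gamma_v,M)\rightarrow H^{i+1}(V,j_!M).$$
A Noetherian affine $\Fp$-scheme has $p$-cohomological dimension at most 1 [SGA4, X.5.1]. Also $H^i(\Gamma_\Sigma,M)\rightarrow H^i(U,M)$ is bijective for $i=1$ and injective for $i=2$. This gives part 1, and part 2 on taking $V={\cal X}-\{w\}$.

Now take $V=\cal X$. The geometric cohomology groups of $j_!M$ are finite, as $\cal X$ is proper [SGA4, XIV.1.2]. By Hochschild--Serre, the groups $H^i({\cal X},j_!M)$ are finite and have Euler characteristic zero. By the sequence they vanish for $i\neq1,2$. Part 3 follows. \epf

Choose the ring of integers $\cO_0$ of a finite extension of ${\bf Q}_p$ over which $\rhobar$, $\mu$ and the $\rho_v$ are defined. Choose a root of unity $\zeta\neq1$ of $p$-power order such that
$$\epsilon=\zeta-1$$
divides a uniformiser of $\cO_0$. Put $\cO=\cO_0[\zeta]$, with uniformiser $\varpi$. After an unramified extension of $\cO_0$, we may assume that both rings have residue field $k$, and that $|k|>\max(|\Phi|,6)$, where $\Phi$ is the set of roots.

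A {\it coefficient ring} is a complete Noetherian local $\cO$-algebra $A$ with residue field $k$. We put $\widehat G(A)=\ker(G(A)\rightarrow G(k))$. Throughout Section 3, lifts to coefficient rings are required to satisfy $\nu\circ\rho=\mu$. They therefore map $\Gamma_K={\rm Gal}(F^{\rm sep}/K)$ into the pro-$p$ group $\widehat G(A)$.

Let $\fg$ be the Lie algebra of $G_k$ and $d$ its dimension. If $A$ is flat over $\cO$, the kernel of $G(A/\epsilon\varpi)\rightarrow G(A/\epsilon)$ is $\fg\otimes_k A/\varpi$. We write its elements as $1+\epsilon X$, and do the same for the adjoint group.

A {\it standard quotient} of $\Gamma_v$ is a quotient that is free pro-$p$ on generators $\phi,\tau_1,\ldots,\tau_s$, such that the unramified character $\Gamma_v\rightarrow{\bf Z}_p$ sending Frobenius to 1 factors through it, with $\phi\mapsto1$ and $\tau_j\mapsto0$. The image of $I_v$ is then the closed normal subgroup generated by the $\tau_j$. Suppose $\Delta$ is a finitely generated pro-$p$ quotient of $\Gamma_v$ through which that character factors. Then $\Delta$ has a minimal set of generators $\phi,\tau_1,\ldots,\tau_s$ with these images in ${\bf Z}_p$. The map $\Gamma_v\rightarrow\Delta$ lifts to the free pro-$p$ group on them by Proposition \ref{coh}(1), and the lift is onto by minimality. So $\Delta$ is dominated by a standard quotient with the same generators.

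Fix a place $v_0\notin S$ that splits completely in $K$. Let $S'\supset S$ be finite with $v_0\notin S'$. A free pro-$p$ quotient $P$ of $\Gamma_{v_0}$ is {\it sufficient for $S'$} if $H^1(P,\fg)$ maps onto the cokernel of $\loc_{S'\cup\{v_0\}}$ for $M=\fg$. By Proposition \ref{coh}, the maximal pro-$p$ quotient is free and sufficient, and so is every large enough standard quotient.

For the next lemma, fix $S'$, a sufficient $P$, a coefficient ring $A$, and the following:
\begin{itemize}
\item lifts $r_v:\Gamma_v\rightarrow H(A)$ for $v\in S'$;
\item a finite set $Q$ of places outside $S'\cup\{v_0\}$ that split completely in $K$;
\item for $u\in Q$, a standard quotient $P_u$ on two generators $\phi_u,\tau_u$, and an element $\theta_u\in\widehat G(A)$.
\end{itemize}
An {\it adapted lift} over a non-zero quotient $A/J$ consists of a lift $r:\Gamma_{S'\cup\{v_0\}\cup Q}\rightarrow H(A/J)$ and elements $g_v\in\widehat G(A/J)$ for $v\in S'$, subject to three conditions. For $v\in S'$ we have $r|_{\Gamma_v}=g_vr_vg_v^{-1}$. At $v_0$, $r$ factors through $P$. At $u\in Q$, it factors through $P_u$ and sends $\tau_u$ to $\theta_u$.

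\begin{lemma}\label{lift}
Every adapted lift over $A/J$ is the reduction of an adapted lift over $A$.
\end{lemma}

\pf The map from $H^1(\Gamma_{S'\cup\{v_0\}\cup Q},\fg)$ to
$$\bigoplus_{v\in S'}H^1(\Gamma_v,\fg)\ \oplus\ \frac{H^1(\Gamma_{v_0},\fg)}{H^1(P,\fg)}\ \oplus\ \bigoplus_{u\in Q}\frac{H^1(\Gamma_u,\fg)}{H^1_{\rm ur}(\Gamma_u,\fg)}$$
is onto. Indeed Proposition \ref{coh}(2) gives a class with any prescribed components at $Q$. Since $P$ is sufficient, its other components can be corrected by a class unramified at $Q$.

By passing to the limit over the rings $A/\fm_A^iJ$, we may assume $\fm_AJ=0$. Proposition \ref{coh}(1) gives some lift $r'$ of $r$ to $A$. At each place in question there is also a local lift of the required form, as $G$ is smooth and $P$ and the $P_u$ are free. It differs from $r'$ by a cocycle in $\fg\otimes J$. Twist $r'$ by a global cocycle so that these differences become coboundaries at $S'$, factor through $P$ at $v_0$, and are unramified at $Q$. The coboundaries are absorbed by the $g_v$, and the other differences preserve the required form. \epf

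\subsection{A density result}

This subsection is pure Lie theory. Let $\fa$ be the Lie algebra of the adjoint group over $k$, and $\iota:\fg\rightarrow\fa$ the natural map. It need not be bijective. Let $\ft\subset\fg$ and $\fs\subset\fa$ be the Lie algebras of the maximal tori, and put $\fg'=\iota\fg$ and $\ft'=\iota\ft$.

Take Chevalley root vectors $X_\alpha$, identified with their images in $\fa$, with root homomorphisms $u_\alpha$ and coroots $h_\alpha=[X_\alpha,X_{-\alpha}]\in\ft$. Let $\Lambda$ be the $\Fp$-span of the $h_\alpha$, so that $\ft=\Lambda\otimes k$. We regard each root $\alpha$ as a linear form on $\fa$ that vanishes on root vectors, and let $\xi_\alpha$ be the coordinate along $X_\alpha$. These forms span $\fa^*$. The adjoint action is written $gY$. For $D$ in $\ft$ or $\fs$,
\begin{equation}\label{sl2}
u_\alpha(x)D=D-x\alpha(D)X_\alpha,\qquad u_\alpha(x)X_{-\alpha}=X_{-\alpha}+xh_\alpha-x^2X_\alpha.
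\end{equation}

Hypothesis $(*)$ is used only through the following two facts.
\begin{enumerate}
\item[(a)] For $\beta\neq\pm\alpha$, the non-zero Cartan integers $\langle\beta,\alpha^\vee\rangle$ and the non-zero structure constants $N_{\alpha\beta}$ are prime to $p$. Each root is non-zero on $\Lambda$, and each $\iota h_\alpha$ is non-zero.
\item[(b)] For $\beta\neq\pm\alpha$, the roots $\alpha$ and $\beta$ are linearly independent on $\ft$.
\end{enumerate}
Fact (a) is clear from the list. For (b), pair $\alpha,\beta$ with $h_\alpha,h_\beta$. The determinant $4-\langle\alpha,\beta^\vee\rangle\langle\beta,\alpha^\vee\rangle$ is a unit, unless $p=3$ and the roots span a system $A_2$, or $p=2$ and they are orthogonal. In those cases they are simple roots, up to signs and the Weyl group. In the Dynkin diagrams allowed by $(*)$, a third simple root $\gamma$ is joined to exactly one of them. Pairing with $h_\gamma$ and using (a) gives independence.

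Formula (\ref{sl2}) and (a) show that
\begin{equation}\label{span}
\mbox{the subgroups $g\Lambda$, for $g\in G(k)$, generate $\fg$ additively.}
\end{equation}

Call $D\in\ft'$ {\it regular} if no root vanishes on it. As $|k|>|\Phi|$, more than half the elements of $\ft'$ are regular, so the regular elements generate $\ft'$ additively.

Let $A$ be a complete Noetherian local $k$-algebra with maximal ideal $\fm$ and residue field $k$. A bar denotes reduction modulo $\fm$. Put $u(x)=\prod_\beta u_\beta(x_\beta)$, in a fixed order. Suppose that $Y\in\fa\otimes A$ has $\overline Y=gD$, with $g\in G(k)$ and $D$ regular. The equations
\begin{equation}\label{diag}
\xi_\beta\big((g\,u(x))^{-1}Y\big)=0\qquad(\beta\in\Phi)
\end{equation}
hold modulo $\fm$ at $x=0$, with diagonal Jacobian matrix $(\beta(D))$. So they have a unique solution $x\in\fm^\Phi$. For $h\in\Lambda$ put
$$z_{g,h}(Y)=g\,u(x)h\in\fg\otimes A.$$
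For $SL_n$ these are $\Fp$-linear combinations of the spectral projectors of $Y$. The element $z_{g,h}(Y)$ is additive in $h$, and is a power series over $k$ in the coordinates of $Y-\overline Y$. Its linear term is $g\Psi_{D,h}g^{-1}$, where
$$\Psi_{D,h}=\sum_{\beta\in\Phi}\frac{\beta(h)}{\beta(D)}\,X_\beta\otimes\xi_\beta\in{\rm Hom}_k(\fa,\fg).$$

Let ${\cal Y}\subset\fa\otimes A$ be an additive subgroup with reduction $\fg'$. Call a $k$-derivation $t:A\rightarrow k$ {\it inner} if there is $X\in\fa$ with $t(Y)=[X,\overline Y]$ for all $Y\in\cal Y$. Let ${\cal M}\subset\fg\otimes A$ be the smallest additive subgroup that contains $z_{g,h}(Y)$ whenever $Y\in{\cal Y}+\iota{\cal M}$ and $z_{g,h}(Y)$ is defined.

\begin{prop}\label{density}
If no non-zero $k$-derivation $A\rightarrow k$ is inner, then $\cal M$ is $\fm$-adically dense in $\fg\otimes A$.
\end{prop}

We need two lemmas.

\begin{lemma}\label{operators}
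Let ${\cal R}\subset{\rm Hom}_k(\fa,\fg)$ be the smallest additive subgroup that contains all the $g\Psi_{D,h}g^{-1}$ and is closed under $(\Psi,\Psi')\mapsto\Psi\iota\Psi'$. Then ${\cal R}={\rm Hom}_k(\fa,\fg)$.
\end{lemma}

\pf The group $\cal R$ is stable under $G(k)$, and scaling $D$ shows that it is a $k$-subspace. The functions $1/\beta$, for $\beta>0$, are linearly independent on the regular elements. Indeed, multiplying a relation by $\prod_{\beta>0}\beta^2$ gives a polynomial of degree less than $|k|$ that vanishes on $\ft'$. That polynomial is zero, and (b) then forces the relation to be trivial. Hence $\cal R$ contains
$$\Theta_\alpha=X_\alpha\otimes\xi_\alpha+X_{-\alpha}\otimes\xi_{-\alpha}.$$
By (\ref{sl2}), the conjugate of $\Theta_\alpha$ by $u_\alpha(x)$ is a polynomial in $x$ of degree at most 2, with linear coefficient $N=X_\alpha\otimes\alpha+h_\alpha\otimes\xi_{-\alpha}$. So $\cal R$ contains $N$, then $\Theta_\alpha\iota N=X_\alpha\otimes\alpha$, and then $h_\alpha\otimes\xi_{-\alpha}$, for every root $\alpha$.

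For $\xi\in\fa^*$ let $W_\xi=\{X\in\fg:X\otimes\xi\in{\cal R}\}$. By composing with the operators just found, we see that $X_{\pm\alpha}\in W_\xi$ implies $h_\alpha\in W_\xi$, and that $h_\alpha\in W_\xi$ implies $X_\beta\in W_\xi$ whenever $\beta(h_\alpha)\neq0$. By (a) and the irreducibility of $\Phi$, we have $W_\xi=\fg$ as soon as $W_\xi$ contains a root vector or a coroot. This is so for $\xi=\alpha$ and $\xi=\xi_\alpha$, which span $\fa^*$. \epf

\begin{lemma}\label{rigid}
Let $\delta:\fg'\rightarrow\fa$ be additive. Suppose that for each $g\in G(k)$ there is $X_g\in\fa$ such that $\delta-[X_g,\cdot]$ kills $g\iota\Lambda$ and maps $g\ft'$ into $g\fs$. Then $\delta=[X,\cdot]$ for some $X\in\fa$.
\end{lemma}

\pf The hypothesis is preserved by conjugating $\delta$ by $G(k)$ and by subtracting any $[X,\cdot]$. It implies
\begin{equation}\label{comm}
[\delta Y,Y']+[Y,\delta Y']=0\qquad(Y,Y'\in g\ft').
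\end{equation}

We first show that $\delta$ is $k$-linear. Let $|k|=p^f$, and write $\delta=\sum_{i=0}^{f-1}\delta_i$ with $\delta_i$ additive and $\delta_i(aY)=a^{p^i}\delta_i(Y)$. Fix $i\neq0$. Replacing $Y$ by $aY$ in (\ref{comm}) gives $[\delta_iY,Y']=0$, so $\delta_i(g\ft')\subset g\fs$ for all $g$. For $g=u_\alpha(-x)$ the form $\xi_\alpha-x\alpha$ vanishes on $g\fs$. Applying it to $\delta_i(gD)$, for $D\in\ft'$, gives
$$-x\,\alpha(\delta_iD)+x^{p^i}\alpha(D)^{p^i}\big(\xi_\alpha(\delta_iX_\alpha)-x\,\alpha(\delta_iX_\alpha)\big)=0\qquad(x\in k).$$
Since $1<p^i<p^i+1<|k|$, we get $\alpha(\delta_iD)=0$ for all $\alpha$. Thus $\delta_i$ kills $\ft'$. By conjugation it kills every $g\ft'$, so it is zero by (\ref{span}).

It follows that $\delta=[X_g,\cdot]$ on all of $g\ft'$. Hence
\begin{equation}\label{toral}
\mbox{the $\fs$-component of $g^{-1}\delta(gD)$ is zero for $D\in\ft'$.}
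\end{equation}
After subtracting $[X_1,\cdot]$ we may assume $\delta(\ft')=0$. The identities below are polynomial in $x,y\in k$, of degree at most 6 in each variable, so we may compare coefficients.

Take $g=u_\alpha(-x)$, $Y=gD$ and $Y'=gD'$. The coefficient of $x$ in (\ref{comm}) gives
$$\big(\alpha(D')\beta(D)-\alpha(D)\beta(D')\big)\,\xi_\beta(\delta X_\alpha)=0.$$
By (b), $\delta X_\alpha=c_\alpha X_\alpha+e_0+e_-X_{-\alpha}$, with $e_0\in\fs$ and $c_\alpha,e_-\in k$. Now (\ref{toral}) says that $e_0+xe_-\iota h_\alpha=0$ for all $x\neq0$. So $\delta X_\alpha=c_\alpha X_\alpha$.

The bilinear map $b(Y,Y')=[\delta Y,Y']+[Y,\delta Y']-\delta[Y,Y']$ therefore vanishes when one argument lies in $\ft'$. It also vanishes on $g\ft'\times g\ft'$. For $g=u_\alpha(-x)u_\beta(-y)$, the coefficient of $xy$ in $b(gD,gD')$ is
$$\big(\alpha(D)\beta(D')-\beta(D)\alpha(D')\big)\,b(X_\alpha,X_\beta).$$
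By (a) and (b), $c_{\alpha+\beta}=c_\alpha+c_\beta$ whenever $\alpha+\beta$ is a root. For $g=u_\alpha(-x)u_{-\alpha}(-y)$, the coefficient of $xy$ in (\ref{toral}) is $-\alpha(D)(c_\alpha+c_{-\alpha})\iota h_\alpha$, so $c_{-\alpha}=-c_\alpha$. Choose $X\in\fs$ with $\alpha(X)=c_\alpha$ for the simple roots. Then $\delta=[X,\cdot]$. \epf

\noindent{\bf Proof of Proposition \ref{density}.} Put ${\cal L}={\cal Y}+\iota\cal M$. By (\ref{span}), $\cal M$ has reduction $\fg$. For $i\geq1$ let $V_i\subset\fm^i/\fm^{i+1}$ be the $k$-span of the coordinates of the elements of ${\cal L}\cap(\fa\otimes\fm^i)$. If $Y_1$ is such an element and $Y_0\in\cal L$ has reduction $gD$ with $D$ regular, then
$$z_{g,h}(Y_0+Y_1)-z_{g,h}(Y_0)\equiv g\Psi_{D,h}g^{-1}Y_1\pmod{\fm^{i+1}}.$$
We may iterate this. By Lemma \ref{operators},
\begin{equation}\label{graded}
\mbox{the image of ${\cal M}\cap(\fg\otimes\fm^i)$ in $\fg\otimes\fm^i/\fm^{i+1}$ contains $\fg\otimes V_i$.}
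\end{equation}
It remains to prove that $V_i=\fm^i/\fm^{i+1}$ for all $i$.

Let $t:A\rightarrow k$ be a $k$-derivation that kills $V_1$. Then $t(Y)$, for $Y\in\cal L$, depends only on $\overline Y$. So $t(Y)=\delta(\overline Y)$ for an additive map $\delta:\fg'\rightarrow\fa$. Take $Y\in\cal L$ with $\overline Y=gD$ and $D$ regular. Let $x$ solve (\ref{diag}), and put $X=\sum t(x_\beta)X_\beta$. Applying $t$ to (\ref{diag}) and to $\iota z_{g,h}(Y)\in\cal L$ gives
$$\delta(gD)-g[X,D]\in g\fs,\qquad\delta(g\iota h)=g[X,\iota h]\quad(h\in\Lambda).$$
The second relation shows that $X$ does not depend on $D$. Since regular elements generate $\ft'$, Lemma \ref{rigid} applies with $X_g=gX$. Thus $t$ is inner, so $t=0$. This proves $V_1=\fm/\fm^2$.

Suppose $V_i=\fm^i/\fm^{i+1}$, and let $a\in\fm^i$ and $b\in\fm$. Choose a root $\alpha$, an $h\in\Lambda$ with $\alpha(h)=1$, and a regular $D$. By (\ref{graded}) there are $Y_0,Y_1,Y_2\in\cal L$ with
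$$\overline Y_0=D,\qquad Y_1\equiv aX_\alpha\ \ ({\rm mod}\ \fm^{i+1}),\qquad Y_2\equiv b\,\iota h\ \ ({\rm mod}\ \fm^2).$$
Write $z=z_{1,h}$. For indeterminates $a',b'$, formula (\ref{sl2}) gives
$$z(D+a'X_\alpha+b'\iota h)=h+\frac{a'}{\alpha(D)+b'}X_\alpha.$$
This identifies the relevant quadratic coefficient of the power series $z$, and so
$$z(Y_0+Y_1+Y_2)-z(Y_0+Y_1)-z(Y_0+Y_2)+z(Y_0)\equiv-\frac{ab}{\alpha(D)^2}X_\alpha$$
modulo $\fm^{i+2}$. Hence $ab\in V_{i+1}$, which completes the induction. \epf

\subsection{A family of lifts}

\noindent{\it A base point.} For each $X\in\fg$ choose a place $v_X$ that splits completely in $K$, these places being distinct and outside $S\cup\{v_0\}$. At $v_X$ choose an unramified lift to $\cO$ that sends Frobenius to an element congruent to $1+\epsilon X$ modulo $\epsilon\varpi$. The map $\cO_0\rightarrow\cO/\epsilon$ factors through $k$. So $\rhobar$ is itself a lift to $\cO/\epsilon$, and it agrees there with these local lifts and with the $\rho_v$.

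Apply Lemma \ref{lift} with $S'=S\cup\{v_X\}_X$, $Q$ empty, and $P$ maximal. Putting $\Sigma=S\cup\{v_0\}$, we get a lift
$$\rho_0:\Gamma_\Sigma\rightarrow H(\cO)$$
that is $\widehat G(\cO)$-conjugate to $\rho_v$ at each $v\in S$. On $\Gamma_K$ it has the form $1+\epsilon y_0$ modulo $\epsilon\varpi$, where $y_0:\Gamma_K\rightarrow\fg$ is {\it surjective}.

The group $\rho_0(\Gamma_{v_0})$ is a compact $p$-adic Lie group, so it is finitely generated. We can therefore fix a standard quotient $P=\langle\phi,\tau_1,\ldots,\tau_s\rangle$ of $\Gamma_{v_0}$ that is sufficient for $S$ and through which $\rho_0|_{\Gamma_{v_0}}$ factors.

\vspace{3mm}
\noindent{\it The lifting ring.} For $v\in S$ put $I'_v=\ker(\rho_v|_{I_v})$. Let $\Pi$ be the quotient of $\Gamma_\Sigma$ by the closed normal subgroup generated by the $I'_v$ and by $\ker(\Gamma_{v_0}\rightarrow P)$. The groups $\Gamma_v/I'_v$ and $P$ are finitely generated. So Proposition \ref{coh}(3) shows that $H^1(\Pi,M)$ is finite for every finite $\Fp[\Pi]$-module $M$. In particular, lifts of $\rhobar$ to $\Pi$ are represented by a coefficient ring $R$.

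\begin{lemma}\label{dim}
The ring $R[1/p]$ is regular of dimension $(s+1)d$ at every closed point.
\end{lemma}

\pf Let $R_v$ represent lifts of $\rhobar$ on $\Gamma_v/I'_v$. This group is an extension of $\widehat{\bf Z}$ by a finite group. With coefficients in a $p$-adic vector space, it has $H^2=0$ and $h^1=h^0$. The completed local rings of $R_v[1/p]$ are lifting rings in characteristic zero [Ki, Section 2.3], so they are regular of dimension $d$.

Pairs $(r,(g_v)_{v\in S})$, with $r$ a lift on $\Pi$ and $g_v\in\widehat G$, are represented by a power series ring over $R$ in $|S|d$ variables. Through the lifts $g_v^{-1}r|_{\Gamma_v}g_v$ it is an algebra over $\widehat\bigotimes R_v$, and it is formally smooth by Lemma \ref{lift}. Let ${\rm Sel}\subset H^1(\Gamma_\Sigma,\fg)$ consist of the classes that are trivial at $S$ and lie in $H^1(P,\fg)$ at $v_0$. The relative tangent space has dimension
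$$\dim{\rm Sel}+\big(d-h^0(\Gamma,\fg)\big)+\sum_{v\in S}h^0(\Gamma_v,\fg).$$
As $P$ is sufficient, $\dim{\rm Sel}=\dim\ker(\loc_\Sigma)+(s+1)d-\dim{\rm coker}(\loc_\Sigma)$. Since $h^0(\Gamma_{v_0},\fg)=d$, Proposition \ref{coh}(3) shows that the relative dimension is $(s+1)d$. The lemma follows. \epf

Let $R_1$ be the quotient of $R$ by the minimal prime contained in the kernel of $\rho_0:R\rightarrow\cO$. In characteristic zero, the homomorphisms from a finite group to $H$ with given projection to $C$ form a variety whose $G$-orbits are open, because $H^1$ vanishes. The scheme ${\rm Spec}\,R_1[1/p]$ is connected and has the rational point $\rho_0$. Therefore, for $v\in S$,
\begin{equation}\label{type}
\mbox{every $\Zbar$-point of $R_1$ is $G(\Qbar)$-conjugate to $\rho_v$ on $I_v$.}
\end{equation}

\noindent{\it A blow-up.} Let $\mathfrak b\subset R_1$ be the smallest ideal containing $\epsilon$ modulo which the universal lift kills the $\tau_j$, and its composite with $\ad$ kills $\Gamma_K$. The point $\rho_0$ maps $\mathfrak b$ onto $\epsilon\cO$, so it extends to the subring $R_1[\mathfrak b/\epsilon]$ of $R_1[1/p]$. Let $B$ be the completion of this subring at the preimage of $(\varpi)$, and let $\rho_B$ be the resulting lift. Then $B$ is a coefficient ring, flat over $\cO$. Put $\overline B=B/\varpi$. By Lemma \ref{dim},
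$$n:=\dim\overline B\geq(s+1)d.$$

Define $y:\Gamma_K\rightarrow\fa\otimes\overline B$ and $f_j\in\fg\otimes\overline B$ by
$$\ad\,\rho_B(\sigma)\equiv1+\epsilon y(\sigma),\qquad\rho_B(\tau_j)\equiv1+\epsilon f_j\pmod{\epsilon\varpi}.$$
The map $y$ is a continuous homomorphism with reduction $\iota y_0$, and
\begin{equation}\label{equiv}
y(\gamma\sigma\gamma^{-1})=\rho_B(\gamma)\,y(\sigma)\qquad(\gamma\in\Gamma).
\end{equation}
Its image $\cal Y$ is finite, since $H^1(\Pi,\Fp[{\rm Gal}(K/F)])$ is finite. Let $A\subset\overline B$ be the closed $k$-subalgebra generated by the coordinates of the elements of $\cal Y$. It is a complete Noetherian local ring.

Let $d_0=\dim\ker\iota$, so $d_0<d$. Choose coordinates on $\fg$ of which $d-d_0$ factor through $\iota$. These coordinates of $f_j$ lie in $A$, because $\iota f_j\in\cal Y$. Let $w_1,\ldots,w_{sd_0}$ be the remaining coordinates of the vectors $f_j-\overline f_j$.

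\begin{lemma}\label{primary}
The ring $\overline B/(\fm_A,w_1,\ldots,w_{sd_0})$ is Artinian.
\end{lemma}

\pf The maximal ideal of $\overline B$ is generated by $\fm_R$, $\fm_A$ and the $w_i$. Work modulo a prime containing $\fm_A$ and the $w_i$. Then $y=\iota y_0$, which has image $\fg'$. By (\ref{equiv}), the element $\rhobar(\gamma)^{-1}\rho_B(\gamma)$ of $\widehat G$ fixes every root vector of $\fa$. As we are over a domain of characteristic $p$, it is central of order prime to $p$. It lies in a pro-$p$ group, so it is trivial. Hence the prime also contains $\fm_R$. \epf

\subsection{End of proof}

\noindent{\it Choice of equations.} A $k$-derivation $A\rightarrow k$ is determined by its values on $\cal Y$. So the inner ones form a space of dimension at most $d$. Choose $b_1,\ldots,b_d\in\fm_A$ such that no non-zero inner derivation kills them all. This property depends only on their classes modulo $\fm_A^2$. Consider the list of $n$ elements
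$$w_1,\ldots,w_{sd_0},\ b_1,\ldots,b_d,\ 0,\ldots,0.$$
We claim that adding suitable elements of $\fm_A^2$ turns it into a system of parameters of $\overline B$.

Suppose that the first $i<n$ entries have been adjusted so as to cut out a scheme of dimension $n-i$. Let $\mathfrak p_1,\ldots,\mathfrak p_l$ be the primes of its components of that dimension. None of them contains $\fm_A$: by Lemma \ref{primary}, such a prime would have dimension at most $\max(sd_0-i,0)<n-i$. Choose $a\in\fm_A$ outside all of them, and let $x$ be the next entry. Each of these primes contains $x+a^m$ for at most one $m$, since $a^m-a^{m'}$ is $a^m$ times a unit when $m<m'$. For large $m$ the element $x+a^m$ thus avoids them all. This proves the claim.

The list has at least $s(d-d_0)$ zeros. So we can write the system of parameters as
$$c_1,\ldots,c_{n-sd}\in\fm_A,\quad\mbox{together with the coordinates of }f_j+m_j\ \ (1\leq j\leq s),$$
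where $m_j\in\fg\otimes A$ and the adjusted $b_i$ are among the $c_i$.

The ring $A'=A/(c)$ has no non-zero inner derivation. So Proposition \ref{density} applies to the image of $\cal Y$ in $\fa\otimes A'$, and gives a dense subgroup ${\cal M}\subset\fg\otimes A'$. A system of parameters remains one after a change by a high enough power of the maximal ideal. Hence there are $m_1,\ldots,m_s\in\cal M$ such that
\begin{equation}\label{artin}
\overline B/(c,\ f_1+m_1,\ldots,f_s+m_s)\ \mbox{ is Artinian.}
\end{equation}

Each element of $\cal M$ is produced in finitely many steps. So there are $\sigma_i\in\Gamma_K$, $g_i\in G(k)$, roots $\alpha_i$, and constants $L_{il},a_{ji}\in\Fp$, for $1\leq i\leq e$, such that in $\fg\otimes A'$
\begin{equation}\label{program}
Z_i=z_{g_i,h_{\alpha_i}}\Big(y(\sigma_i)+\sum_{l<i}L_{il}\,\iota Z_l\Big),\qquad m_j=\sum_ia_{ji}Z_i.
\end{equation}
Put $L_{il}=0$ for $l\geq i$. By (\ref{span}) we may lengthen the sequence so that the reductions $\overline Z_i$ span $\fg$.

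\vspace{3mm}
\noindent{\it Choice of places.} The kernel of $y$ is open and normal in $\Gamma$. By Chebotarev's theorem, choose a set $Q=\{u_1,\ldots,u_e\}$ of $e$ places outside $\Sigma$ that split completely in $K$, with decomposition groups for which $y({\rm Frob}_{u_i})=y(\sigma_i)$. The chosen decomposition groups single out places $\tilde v_0$ and $\tilde u_i$ of $K$.

Apply Proposition \ref{coh}(2) over $K$, omitting the place $\tilde u_i$. We get a character $\chi_i:\Gamma_K\rightarrow\Fp$, unramified outside the places above $\Sigma\cup Q$, such that:
\begin{itemize}
\item at $\tilde v_0$ it factors through $P$, and $\chi_i(\tau_j)=a_{ji}$;
\item at $\tilde u_l$, for $l\neq i$, it is unramified and sends Frobenius to $L_{li}$;
\item at every other place above $\Sigma\cup Q$, except $\tilde u_i$, it is trivial.
\end{itemize}
We may also assume that $\chi_i$ is ramified at $\tilde u_i$. Indeed, by Proposition \ref{coh}(3), the characters that are trivial at all the other places above $\Sigma\cup Q$ restrict onto a subgroup of finite index in the infinite group $H^1(\Gamma_{u_i},\Fp)$. If necessary we add one of them that is ramified. The unramified character and $\chi_i$ then map $\Gamma_{u_i}$ onto ${\bf Z}_p\times\Fp$. So there is a standard quotient $P_{u_i}$ through which $\chi_i$ factors, with $\chi_i(\phi_{u_i})=0$ and $\chi_i(\tau_{u_i})=1$.

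\vspace{3mm}
\noindent{\it The new family.} Let $B'=B[[x_{i\beta}:1\leq i\leq e,\ \beta\in\Phi]]$ and $\overline B{}'=B'/\varpi$. Lift $g_i$ to $\tilde g_i\in G(\cO)$, and put
$$\gamma_i=\tilde g_i\,u(x_i),\qquad\theta_{u_i}=\gamma_i\,\alpha_i^\vee(\zeta)\,\gamma_i^{-1},\qquad\widetilde Z_i=\gamma_ih_{\alpha_i}\in\fg\otimes\overline B{}'.$$
Then $\theta_{u_i}\equiv1+\epsilon\widetilde Z_i$ modulo $\epsilon\varpi$. The group $\Gamma$ acts on $\fg\otimes\overline B{}'$ through $\rho_B$, with $\Gamma_K$ acting trivially. Let $\kappa$ be a cocycle on $\Gamma_{\Sigma\cup Q}$ representing
$$\sum_i{\rm cores}_{K/F}(\chi_i\otimes\widetilde Z_i).$$
By the double coset formula, $\kappa$ is a coboundary at each $v\in S$, and it equals $\sum_i\chi_i\otimes\widetilde Z_i$ on $\Gamma_{v_0}$ and on each $\Gamma_{u_l}$. So $(1+\epsilon\kappa)\rho_B$ gives an adapted lift over $B'/\epsilon\varpi$ for the data $S'=S$, $r_v=\rho_B|_{\Gamma_v}$, $P_{u_i}$ and $\theta_{u_i}$. By Lemma \ref{lift} it comes from an adapted lift $\rho'$ over $B'$. Modulo $\epsilon\varpi$ we have
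\begin{eqnarray*}
\rho'(\tau_j)&\equiv&1+\epsilon\Big(f_j+\sum_ia_{ji}\widetilde Z_i\Big),\\
\ad\,\rho'(\phi_{u_i})&\equiv&1+\epsilon\Big(y(\sigma_i)+\sum_{l<i}L_{il}\,\iota\widetilde Z_l\Big).
\end{eqnarray*}

On the formal groups of $G$ and of its adjoint group, use the big cell coordinates centred at the identity. Let $B''$ be the quotient of $B'$ by the following elements:
\begin{enumerate}
\item lifts of $c_1,\ldots,c_{n-sd}$;
\item the $d$ coordinates of each $\rho'(\tau_j)$, divided by $\epsilon$;
\item the $|\Phi|$ root coordinates of each $\ad(\gamma_i^{-1}\rho'(\phi_{u_i})\gamma_i)$, divided by $\epsilon$.
\end{enumerate}
Modulo $\varpi$ and the $c_i$, the equations of the third kind are the equations (\ref{diag}) for the successive steps of (\ref{program}). They eliminate the variables $x_1,x_2,\ldots,x_e$ in turn, and give $\widetilde Z_i=Z_i$. The equations of the second kind then become $f_j+m_j=0$. So $B''/\varpi$ is the non-zero Artinian ring (\ref{artin}), and $B''$ is finite over $\cO$.

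We have imposed $n+e|\Phi|$ equations on a local ring of dimension $1+n+e|\Phi|$. Hence $\dim B''\geq1$, and there is an $\cO$-algebra homomorphism $B''\rightarrow\Zbar$. Let $\rho$ be the corresponding specialisation of $\rho'$.

\vspace{3mm}
\noindent{\it Properties of $\rho$.} The lift $\rho$ is unramified outside $\Sigma\cup Q$. It is unramified at $v_0$ because it kills the $\tau_j$. The elements $\rho(\phi_{u_i})$ and $\rho(\tau_{u_i})$ lie in one torus. So $\rho(I_{u_i})$ is generated by $\rho(\tau_{u_i})$, which is conjugate to $\alpha_i^\vee(\zeta)$ and has finite order. At $v\in S$, $\rho$ is conjugate to a specialisation of $\rho_B$, and (\ref{type}) applies.

Finally let $\fm$ be the maximal ideal of $\Zbar$. The image of $\rho$ contains elements congruent to $1+\epsilon\overline Z_i$ modulo $\epsilon\fm$. Their $m$-fold commutators are congruent to $1+\epsilon^mW$ modulo $\epsilon^m\fm$, where $W$ runs over the $m$-fold brackets of the $\overline Z_i$. These brackets span $\fg$, since the $\overline Z_i$ do and $\fg$ is perfect by (a). For large $m$, the logarithms of the commutators therefore span ${\rm Lie}(G_{\Qbar})$. They lie in the Lie algebra of the Zariski closure of $\rho(\Gamma)$, so that closure contains $G$. This proves Theorem \ref{simple}. \epf

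\section{General reductive groups}

We now deduce Theorem \ref{main}. In characteristic $p$, isogenies cause no difficulty.

\begin{lemma}\label{isogeny}
Let $\varphi:H\rightarrow H'$ be a homomorphism with finite kernel that induces a central isogeny of identity components. Let $\cal G$ be $\Gamma_v$, or $\Gamma_\Sigma$ with $\Sigma$ finite and non-empty. If $\overline r:{\cal G}\rightarrow H(\Fbar)$ is continuous, then every lift of $\varphi\circ\overline r$ has the form $\varphi\circ r$ for a lift $r$ of $\overline r$.
\end{lemma}

\pf The two given maps define a homomorphism from $\cal G$ to $H(k)\times_{H'(k)}H'(\cO)$, for some $\cO$ with residue field $k$. Consider the preimage of this group in $H(\Zbar)$. It maps onto the group, since the isogeny is finite and flat, and the kernel is a finite $p$-group. It is defined over a finite extension of $\cO$, since a $p$-adic field has finitely many extensions of bounded degree. Now use Proposition \ref{coh}(1). \epf

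\noindent{\it The case $H=\Aut(G)$ with $G$ almost simple.} The surjection $\widetilde H\rightarrow\Aut(G)$ has kernel $T$. The group $\Gamma$ acts on $T(\Fbar)$ through $\rhobar$ by permuting the simple coroots. Tate's theorem says that $H^2({\rm Gal}(L^{\rm sep}/L),{\bf Q}/{\bf Z})=0$ for every global field $L$ [S, Theorem 4]. With Shapiro's lemma, it gives $H^2(\Gamma,T(\Fbar))=0$. So $\rhobar$ comes from a homomorphism into $\widetilde H(\Fbar)$.

Enlarge $S$ to contain the ramification of that homomorphism, and choose unramified lifts $\rho_v$ of $\rhobar$ at the new places. Apply Lemma \ref{isogeny} to $\widetilde H\rightarrow\Aut(G)\times C$ and the pairs $(\rho_v,\mu)$. This gives local lifts as in Theorem \ref{simple}. The image in $\Aut(G)$ of the lift given by that theorem has properties 1--3.

\vspace{3mm}
\noindent{\it The case $H=\Aut(G)$.} The group $\Gamma$ permutes the simple factors $G_j$ of $G$. For each orbit, add to $S$ a new place that splits completely in $K$. Take there a ramified lift of order $p$, with values in the adjoint group of a single factor in the orbit.

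For each orbit choose a factor $G_i$, and let $F_i$ be the fixed field of its stabiliser. The action of $\Gamma$ through $\rhobar$ on the product of the factors in the orbit is induced from the action of the stabiliser on $G_i$. The $\rho_v$ provide lifts of the latter action, with finite inertia, at all places of $F_i$ above $S$. Apply the previous case over $F_i$, induce the result to $\Gamma$, and take the product over the orbits. This gives a lift $\rho$ with property 1, and with property 3 by Mackey's formula.

The Lie algebra $\mathfrak h$ of the Zariski closure of $\rho(\Gamma)$ surjects onto each ${\rm Lie}(G_j)$. At each added place, some element $\theta$ of the image of inertia acts non-trivially on exactly one factor $G_j$. So $\mathfrak h\cap{\rm Lie}(G_j)$ contains $(\theta-1)\mathfrak h\neq0$. It is an ideal of ${\rm Lie}(G_j)$, hence all of it. By conjugating, we see that $\mathfrak h$ contains every factor. This is property 2.

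\vspace{3mm}
\noindent{\it The general case.} Put $C_1=H/H^{\rm der}$, an extension of a finite group by a torus $C_1^0$. Let $\Delta$ be the image of $\rhobar$ in $C_1(\Fbar)$, and $m$ its order. The obstruction to lifting the finite group $\Delta$ is killed by $m$. So the image of $\rhobar$ in $C_2=C_1/C_1^0[m]$ has a lift with finite image. Pair it with the lift of $\ad\circ\rhobar$ from the previous case, and apply Lemma \ref{isogeny} to $H\rightarrow\Aut(G)\times C_2$, for a large enough finite $\Sigma$. This map has finite kernel, so the resulting lift of $\rhobar$ has properties 1--3. This proves Theorem \ref{main}. \epf

\noindent{\bf Remarks.}
\begin{itemize}
\item Auxiliary ramification cannot be avoided, even if property 2 is dropped. By [LX], some fields $F$ have infinitely many irreducible, geometric, everywhere unramified representations into $GL_2(\Fbar)$, and only finitely many of these have an everywhere unramified lift.
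\item We do not know whether Theorem \ref{main} holds in the cases with $p\leq3$ that $(*)$ excludes. Fact (a) or (b) of Section 3.2 fails in each of them.
\item The proof gives no bound on the number of auxiliary places or on the coefficient field. For groups other than $GL_n$ it gives cusp forms on general linear groups, one for each irreducible representation of a connected $H$. We do not construct a cusp form on the group dual to $H$.
\end{itemize}

\section{References}

\begin{list}{}{\leftmargin=0pt \itemsep=1mm}

\item {[A]} Abe, T., {\it Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. 31 (2018), 921--1057.

\item {[BK]} B\"ockle, G., Khare, C., {\it Mod $\ell$ representations of arithmetic fundamental groups I: an analog of Serre's conjecture for function fields}, Duke Math. J. 129 (2005), 337--369.

\item {[dJ]} de Jong, A. J., {\it A conjecture on arithmetic fundamental groups}, Israel J. Math. 121 (2001), 61--84.

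\item {[EK]} Emerton, M., Kisin, M., {\it Unit $L$-functions and a conjecture of Katz}, Ann. of Math. 153 (2001), 329--354.

\item {[FKP]} Fakhruddin, N., Khare, C., Patrikis, S., {\it Lifting and automorphy of reducible mod $p$ Galois representations over global fields}, Invent. Math. 228 (2022), 415--492.

\item {[HR]} Hamblen, S., Ramakrishna, R., {\it Deformations of certain reducible Galois representations II}, Amer. J. Math. 130 (2008), 913--944.

\item {[K]} Khare, C., {\it On isomorphisms between deformation rings and Hecke rings}, Invent. Math. 154 (2003), 199--222.

\item {[Ke]} Kedlaya, K., {\it Swan conductors for $p$-adic differential modules II: global variation}, arXiv:0705.0031.

\item {[Ki]} Kisin, M., {\it Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009), 1085--1180.

\item {[Ko]} Koshikawa, T., {\it Overconvergent unit-root $F$-isocrystals and isotriviality}, arXiv:1511.02884.

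\item {[KW]} Khare, C., Wintenberger, J.-P., {\it On Serre's conjecture for 2-dimensional mod $p$ representations of ${\rm Gal}(\overline{\bf Q}/{\bf Q})$}, Ann. of Math. 169 (2009), 229--253.

\item {[La]} Laszlo, Y., {\it A non-trivial family of bundles fixed by the square of Frobenius}, C. R. Acad. Sci. Paris 333 (2001), 651--656.

\item {[Lu]} Luo, Y., {\it Lifting mod $p$ Galois representations over global fields}, arXiv:2612.44356.

\item {[LX]} Luo, Y., Xu, Y., {\it On the bounded-conductor finiteness conjecture in equal characteristic}, arXiv:2609.11456.

\item {[R]} Ramakrishna, R., {\it Deforming Galois representations and the conjectures of Serre and Fontaine--Mazur}, Ann. of Math. 156 (2002), 115--154.

\item {[S]} Serre, J.-P., {\it Modular forms of weight one and Galois representations}, in {\it Algebraic number fields} (Durham, 1975), Academic Press, 1977, 193--268.

\item {[SGA4]} Artin, M., Grothendieck, A., Verdier, J.-L., {\it Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Tome 3, Lecture Notes in Math. 305, Springer, 1973.

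\item {[Ts]} Tsuzuki, N., {\it Finite local monodromy of overconvergent unit-root $F$-isocrystals on a curve}, Amer. J. Math. 120 (1998), 1165--1190.

\end{list}

\end{document}
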